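\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Wt}{W_{\mathrm{typ}}}
\newcommand{\Wm}{W_{\max}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[The one-phase problem in random media]{Large scale regularity and a roughening transition for the one-phase problem in random media}
\author{Claude}
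\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the one-phase Bernoulli functional in isotropic media generated by a Poisson point process, with disorder of any strength. We prove (1) a large scale $C^{1,\alpha}$ estimate for flat free boundaries, (2) in dimensions $d\geq4$, that every hyperplane carries a plane-like minimizer and that every flat entire minimizer is plane-like, (3) that the free boundary with planar data in a large ball has bounded fluctuations if and only if $d\geq 4$. The resulting rates of homogenization are sharp up to constants for $d\neq3$, and up to a power of the logarithm for $d=3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about minimizers of the Alt--Caffarelli functional
\begin{equation}\label{e.J}
J(u,U)=\int_U|\nabla u|^2+Q(x)^2\one_{\{u>0\}}\,dx,\qquad U\subset\R^d,\quad d\geq2,
\end{equation}
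when $Q$ is a stationary random field. In the basic example $Q$ takes one positive value on the union of equal balls centered at the points of a Poisson process, and another positive value elsewhere. The general hypotheses (Q1)--(Q4) are in Section \ref{s.assumptions}. We normalize $\E Q^2=1$. The effective functional $J_0$ then has $Q\equiv1$, and its simplest minimizers are the half-plane solutions $(x\cdot\nu-c)_+$.

Feldman \cite{F} proved that flat minimizers in periodic media inherit regularity from $J_0$. His Liouville theorem places a flat entire minimizer within $O(r^{1-\beta})$ of a half-plane solution on $B_r$, for a small $\beta>0$, and he asks whether the distance is bounded. He also remarks that his method should apply to mixing random fields $Q$. It does not identify the true size of the error. In a random medium it is not even clear that there is an entire minimizer near a given hyperplane, because the known constructions rely on periodicity.

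A scaling heuristic in the manner of Imry and Ma \cite{IM} suggests what to expect. Displacing a flat free boundary by $A$ over a region of diameter $r$ costs energy $A^2r^{d-2}$, and can gain $(Ar^{d-1})^{1/2}$ from the medium. These balance when $A^3=r^{3-d}$. We prove that there is indeed a transition, with three as the last rough dimension.

Say that $u$ is \emph{$A$-flat in a set $V$ about $(y,\nu)$}, where $|\nu|=1$, if
\[
((x-y)\cdot\nu-A)_+\leq u(x)\leq((x-y)\cdot\nu+A)_+\quad\text{for }x\in V.
\]
When $(y,\nu)$ is not mentioned it is $(0,e_d)$. For $r\geq1$ put
\[
\rho(r)=\begin{cases}(r\log(2+r))^{1/3}&d=2,\\ (\log(2+r))^{18}&d=3,\\ (\log(2+r))^{1/d}&d\geq4.\end{cases}
\]
Our first result holds for all minimizers simultaneously, so their boundary values may depend on the medium.

\begin{theorem}[Large scale $C^{1,\alpha}$ estimate]\label{t.reg}
Assume (Q1)--(Q3) and let $0<\alpha<1$. There are constants $\delta_0,C>0$ and a $\Z^d$-stationary field $\cX\geq1$, constant on unit cubes, with $\PP(\cX(0)>t)\leq Ce^{-t/C}$, such that almost surely the following holds. Let $u$ be a minimizer in $B_R(y)$ with $y\in\partial\{u>0\}$, and let $u$ be $\delta R$-flat there about $(y,\nu)$, with $\delta\leq\delta_0$. Then for each $1\leq r\leq R$ there is a unit vector $\nu_r$ such that $u$ is $A_r$-flat in $B_r(y)$ about $(y,\nu_r)$, where
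\[
A_r=C(r/R)^\alpha\delta r+\cX(y)\rho(r),\qquad |\nu_r-\nu|\leq C\delta+\cX(y)\frac{\rho(r)}r .
\]
\end{theorem}

Rare regions of the medium prevent a uniform bound on the distance to a plane. The appropriate form of Feldman's question is whether that distance is bounded by a stationary field. Let $W(u;y,\nu)$ be the least $A$ such that $u$ is $A$-flat about $(y,\nu)$ on the line $y+\R\nu$. It bounds both the error in $u$ and the displacement of the free boundary on that line. Call an entire minimizer \emph{flat at infinity} if, for some free boundary point $y$ and a sequence $R\to\infty$, it is $\delta_0R$-flat in $B_R(y)$ about some $(y,\nu_R)$. Here $\delta_0$ corresponds to $\alpha=1/2$.

\begin{theorem}[Plane-like minimizers and the Liouville property]\label{t.plane}
Assume (Q1)--(Q3) and $d\geq4$. There is a $\Z^d$-stationary field $\cY$, with $\E\sup_{B_1}\cY^p<\infty$ for all $p<\infty$, such that almost surely the following hold.
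\begin{enumerate}[label=(\roman*)]
\item For every $\nu\in S^{d-1}$ and $c\in\R$ there is an entire minimizer $u$ with
\begin{equation}\label{e.planelike}
W(u;y,\nu)\leq\cY(y)\quad\text{for all $y$ with }y\cdot\nu=c.
\end{equation}
\item Every entire minimizer which is flat at infinity satisfies \eqref{e.planelike} for some $\nu$ and $c$.
\end{enumerate}
\end{theorem}

The third result gives the rate of homogenization and exhibits the transition. Let $u_R$ be a measurably chosen minimizer in $B_R$ with boundary values $(x_d)_+$, extended by $(x_d)_+$. For $y\in\{x_d=0\}$ write $W(y)=W(u_R;y,e_d)$, and define the typical and the maximal error by
\[
\Wt(R)=\sup_{|y|\leq R/2}\big(\E\, W(y)^2\big)^{1/2},\qquad \Wm(R)=\big(\E\sup_yW(y)^2\big)^{1/2}.
\]

\begin{theorem}[Rate of homogenization]\label{t.rate}
Assume (Q1)--(Q4). For all large $R$,
\[
\begin{array}{ll}
cR^{1/3}\leq\Wt(R)\leq\Wm(R)\leq CR^{1/3}&\text{if }d=2,\\[3pt]
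c(\log R)^{1/3}\leq\Wt(R)\leq\Wm(R)\leq C(\log R)^{18}&\text{if }d=3,\\[3pt]
c\leq\Wt(R)\leq C,\qquad c(\log R)^{1/d}\leq\Wm(R)\leq C(\log R)^{1/d}\quad&\text{if }d\geq4.
\end{array}
\]
The upper bounds do not require (Q4).
\end{theorem}

For the coefficient $Q(x/\ep)$ in the unit ball, the typical error is therefore of exact order $\ep^{2/3}$ when $d=2$ and $\ep$ when $d\geq4$. The rate $\ep$ fails when $d=3$.

The proofs use three devices. The first is to deform a minimizer and the Poisson points together, by a volume preserving flow whose strain vanishes on the reference hyperplane. The flow preserves the law of the medium. It is also nearly rigid at the free boundary, so the microscopic surface energy, about which we know nothing, barely changes. Concentration of the minimal energy then forces an approximate Neumann condition on $u-x_d$. The second device is an auxiliary problem in which the medium is made homogeneous outside a strip. Comparison with finitely many such problems transfers the Neumann condition to every flat minimizer. For $d\geq4$ its errors are summable over scales. Finally, for the lower bounds in $d=2,3$, the same flow computes the covariance of the Neumann flux with a weighted count of nearby Poisson points.

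\begin{remark}
Every entire minimizer with nonempty free boundary is flat at infinity in those dimensions where all minimizing cones of $J_0$ are flat. Indeed, its blow-downs are nontrivial entire minimizers of $J_0$, by the ergodic theorem and Lemma \ref{l.compact}, and the Weiss monotonicity formula makes them half-plane solutions. This covers $d\leq4$ by \cite{JS}, and $d=5,6$ by the recent preprint \cite{OAI}. Our theorems do not use these results.
\end{remark}

\begin{remark}
We have not found the exact power of the logarithm for $d=3$. We expect the lower bound to be sharp for $\Wt$. Isotropy and the Poisson structure are used in an essential way. We do not treat a random coefficient in the gradient term, or almost minimizers.
\end{remark}

\subsection{Literature}
Large scale regularity goes back to Avellaneda and Lin \cite{AL}, and in random media to Armstrong and Smart \cite{AS}. For free boundaries it was developed by Aleksanyan and Kuusi \cite{AK} for the obstacle problem, and by Feldman \cite{F} and Abedin and Feldman \cite{AF} for periodic Bernoulli problems. These works start from a suboptimal rate of homogenization. Our iteration instead follows the linearization scheme of De Silva \cite{DS}. Plane-like minimizers in periodic media were constructed by Caffarelli and de la Llave \cite{CL} for perimeters, and by Valdinoci \cite{Val} for functionals of Bernoulli type.

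For $d=2$, \eqref{e.J} models a contact line on a chemically disordered surface. The elasticity of such a line was computed by Joanny and de Gennes \cite{JdG}, and the equilibrium roughness exponent $1/3$ is a well known prediction; see \cite{HM}.

The closest mathematical work concerns graphs with a quadratic gradient energy in a random potential: Dembin, Elboim, Hadas and Peled \cite{DEHP}, Dembin, Elboim and Peled \cite{DEP}, and Otto, Palmieri and Wagner \cite{OPW}. In particular \cite{DEP} proves a transition between rough and localized surfaces in a Brownian potential. We take from these papers the idea of shifting surface and disorder together and then using concentration. There the shift changes the energy by an exact quadratic identity. Here there is no such identity, and the free boundary need not be a graph. Localization of lattice interfaces at weak disorder was proved in \cite{BK,BGP}, and regularity of curves in a weak random field up to a large finite scale in \cite{RW}. Bounding fluctuations below by correlation with linear statistics of the disorder is in the spirit of Wehr and Aizenman \cite{WA}.

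\section{Background results}

\subsection{Assumptions and conventions}\label{s.assumptions}
Let $\omega$ be a Poisson point process of unit intensity in $\R^d$, and let $Q(x,\omega)=q(\omega-x)$ for a measurable function $q$.
\begin{enumerate}[label=(Q\arabic*)]
\item $\Lambda^{-1}\leq q\leq\Lambda$ and $\E q^2=1$.
\item $q(\omega)$ depends only on $\omega\cap B_\Lambda$ and is invariant under rotations of $\omega$.
\item Let $\osc_\delta(\omega)$ be the supremum of $|q(\omega')^2-q(\omega)^2|$ over all $\omega'$ obtained by moving each point of $\omega$ by at most $\delta$. Then $\E\osc_\delta\leq\Lambda\delta$ for $0<\delta\leq1$.
\item $\kappa:=\int_{\R^d}\E[q(\omega\cup\{x\})^2-q(\omega)^2]\,dx\neq0$.
\end{enumerate}
The number $\kappa$ is the derivative of $\E q^2$ with respect to the intensity \cite[Chapter 19]{LP}. The basic example satisfies all four conditions after normalization.

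We write $f=Q^2-1$ and $x=(x',x_d)$, and identify $\R^{d-1}$ with $\{x_d=0\}$. Constants $c,C$ depend only on $d$, $q$, and where relevant $\alpha$. A statement holds with probability at least $p$ if it holds on an event of probability at least $p$. The law of $Q$ is invariant under rigid motions, so an estimate proved about $(0,e_d)$ holds about any given $(y,\nu)$.

We use McDiarmid's inequality \cite{McD}. If $X$ depends on the restrictions of $\omega$ to $n$ unit cubes, and changes by at most $C$ when one of these is altered, then
\begin{equation}\label{e.mcd}
\PP(|X-\E X|>t)\leq2e^{-ct^2/n}.
\end{equation}
Call the medium \emph{$K$-uniform at $(y,\ell)$} if $|\fint_\square f|\leq1/K$ for all cubes $\square$ of the grid $(\ell/K)\Z^d$ which meet $B_{K\ell}(y)$. By \eqref{e.mcd}, for $\ell\geq1$ this holds for all $y\in B_r$ except with probability
\begin{equation}\label{e.uniform}
C(K)(1+r/\ell)^de^{-c(K)\ell^d}.
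\end{equation}
We also use that volume preserving diffeomorphisms preserve the law of $\omega$, and the Mecke formula \cite[Theorem 4.1]{LP}
\[
\E\sum_{X\in\omega}g(X,\omega)=\int\E\, g(x,\omega\cup\{x\})\,dx .
\]

\subsection{Minimizers with bounded measurable coefficients}
In this subsection $Q$ is any measurable function with values in $[\Lambda^{-1},\Lambda]$. A \emph{minimizer in $U$} is a nonnegative $u\in H^1_{loc}(U)$ which minimizes $J$ under compactly supported perturbations. By \cite[Sections 2 and 3]{AC}, $u$ is locally Lipschitz, subharmonic, and harmonic in $\{u>0\}$. Moreover, if $B_{2r}(y)\subset U$, then
\begin{equation}\label{e.AC}
\sup_{B_r(y)}|\nabla u|\leq C\Big(1+\frac{u(y)}r\Big),\qquad\text{and}\qquad\sup_{B_r(y)}u\geq cr\ \text{ if }y\in\overline{\{u>0\}}.
\end{equation}
If $u$ is $A$-flat in $U$, then $v=u-x_d$ is harmonic and bounded by $A$ in $U\cap\{x_d>A\}$. With \eqref{e.AC} this gives
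\begin{equation}\label{e.grad}
|\nabla u(x)-e_d|\leq\frac{CA}{A+|x_d|}\quad\text{if }u(x)>0\text{ and }\operatorname{dist}(x,\partial U)\geq\frac{A+|x_d|}{10}.
\end{equation}
Our comparison arguments rest on the identity
\begin{equation}\label{e.lattice}
J(u\wedge w,U)+J(u\vee w,U)=J(u,U)+J(w,U).
\end{equation}
The next two lemmas are standard. Proofs are in the Appendix.

\begin{lemma}[Planar barriers]\label{l.barrier}
Let $U$ be bounded, let $u$ minimize $J$ in $u+H^1_0(U)$, and let $\pi=(\lambda x_d+c)_+$ with $\lambda>0$. If $Q\geq\lambda$ on $\{\pi=0\}$ and $u\leq\pi$ on $\partial U$, then $u\leq\pi$. If $Q\leq\lambda$ on $\{\pi>0\}$ and $u\geq\pi$ on $\partial U$, then $u\geq\pi$.
\end{lemma}

\begin{lemma}[Compactness]\label{l.compact}
Let $u_n$ be locally uniformly bounded minimizers for coefficients with $Q_n^2\rightharpoonup Q^2$ weakly-$*$. A subsequence converges locally uniformly to a minimizer $u$ for $Q$, and interior limits of free boundary points are free boundary points. If $u=(x_d+c)_+$, then on compact sets $(x_d+c-\ep_n)_+\leq u_n\leq(x_d+c+\ep_n)_+$ with $\ep_n\to0$.
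\end{lemma}

Minimizers of $J_0$ satisfy $|\nabla u|=1$ on the free boundary in the viscosity sense \cite[Chapter 7]{Vel}. They therefore satisfy De Silva's improvement of flatness \cite{DS}, which on iteration is the flatness estimate of Theorem \ref{t.reg} with $\cX=0$ and some $\alpha>0$. Letting $R\to\infty$ shows that a minimizer of $J_0$ which is $1$-flat in $\R^d$ equals $(x_d+c)_+$ for some $|c|\leq 1$.

\begin{lemma}\label{l.small}
For $\tau>0$ and $K_1\geq1$ there is $K_2$ with the following property. Let the medium be $K_2$-uniform at $(y,A)$, where $y_d=0$, and let $u$ be an $A$-flat minimizer in $B_{K_2A}(y)$. Then, for some $|a|\leq A$,
\[
(x_d+a-\tau A)_+\leq u\leq(x_d+a+\tau A)_+\quad\text{in }B_{2K_1A}(y).
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $K_2\to\infty$ and rescale by $A$. By Lemma \ref{l.compact} a subsequence converges to a $1$-flat entire minimizer of $J_0$. This is a half-plane solution, and the last assertion of that lemma gives a contradiction.
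\end{proof}

\section{Bending the medium}\label{s.bend}

Fix a large constant $C_0$ and lengths with $C_0\leq A$ and $C_0A\leq h\leq r$. Let
\[
U=\{|x'|<2r,\ |x_d|<h\}.
\]
Let $\varphi(x')$ be smooth and supported in $\{|x'|<r\}$, with $|D^k\varphi|\leq Cr^{-k}$ for $0\leq k\leq4$. For an $A$-flat minimizer $w$ we consider the flux
\[
F_\varphi(w)=\int\varphi(x')\big(\partial_dw(x',2A)-1\big)\,dx' .
\]

Let $\chi\in C_c^\infty(-\frac12,\frac12)$ equal $1$ on $[-\frac14,\frac14]$, and put $g(t)=\frac12t^2\chi(t/h)$. Define
\begin{equation}\label{e.xi}
\xi=\big(-g'(x_d)\nabla\varphi,\ \varphi+g(x_d)\Delta\varphi\big),\qquad\hat\xi=\chi(x_d/h)\,\xi,
\end{equation}
and let $\Psi_s$ and $\Phi_s$ be their respective flows. Since $\dv\xi=0$, the configuration $\Psi_s\omega$ has the same law as $\omega$. Since $\hat\xi$ is compactly supported in $U$, the function $w_s=w\circ\Phi_s^{-1}$ has the boundary values of $w$. We take $|s|\leq cA$, with $c$ so small that no point moves by more than $A/4$. Then $\Phi_s=\Psi_s$ on $\{|x_d|\leq3A\}$.

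Let $S$ be a deterministic set containing $\{|x_d|<A\}$, and let $J^S$ be the functional with $1+f\one_S$ in place of $Q^2$. Define
\[
M_s=\int_{S\cap\Phi_s(U\cap\{x_d>A\})}f(x,\Psi_s\omega)\,dx,\qquad
Y_s=\int_{U\cap\{|x_d|<A\}}\osc_{\delta}(\omega-x)\,dx,
\]
where $\delta=C|s|A/r^2\leq1$. By (Q1) and (Q3),
\begin{equation}\label{e.means}
\E M_s=0,\qquad\E Y_s\leq C|s|A^2r^{d-3}.
\end{equation}

\begin{lemma}\label{l.bend}
Let $w\in H^1(U)$ be an $A$-flat minimizer of $J^S(\cdot\,;\omega)$ in $U$, and let $E=\{w>0\}\cap\{x_d<A\}$. Then
\begin{multline}\label{e.bend}
J^S(w_s,U;\Psi_s\omega)-J^S(w,U;\omega)\leq2sF_\varphi(w)+M_s-M_0+Y_s\\
+\Lambda^2|\Phi_s(E)\setminus S|+C\Big(\frac{s^2}h+|s|\frac{A^2}{h^2}\log\frac hA\Big)r^{d-1}.
\end{multline}
\end{lemma}

\begin{proof}
1. (Strain) In $\{|x_d|\leq h/4\}$ we have $\xi=(-x_d\nabla\varphi,\varphi+\frac12x_d^2\Delta\varphi)$. The terms $\pm\nabla\varphi$ cancel in the symmetric part of $D\xi$, so in this strip
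\begin{equation}\label{e.strain}
|D\xi+D\xi^T|\leq C|x_d|/r^2,\qquad|D^2\xi|\leq C/r^2 .
\end{equation}
In all of $\R^d$ we have $|D^k\xi|+|D^k\hat\xi|\leq Ch^{-k}$ for $k\leq2$, and $|D\hat\xi+D\hat\xi^T|\leq C|x_d|/h^2$.

2. (Homogeneous part) The function $w$ is $C$-Lipschitz on the support of $\hat\xi$, and $D\Phi_s=I+sD\hat\xi+O(s^2/h^2)$. Changing variables gives
\[
J_0(w_s,U)-J_0(w,U)\leq s\int_{\{w>0\}}(|\nabla w|^2+1)\dv\hat\xi-2\nabla w\cdot D\hat\xi\,\nabla w\ dx+C\frac{s^2}hr^{d-1}.
\]
The integrand involves only the symmetric part of $D\hat\xi$. Hence $\{|x_d|\leq2A\}$ contributes $O(A^2r^{d-3})$ to the integral. In $\{x_d>2A\}$ write $w=x_d+v$. With primes denoting horizontal components and derivatives, the integrand is
\[
2\dv'\hat\xi'+2\big[\dv'(\hat\xi'\partial_dv)-\partial_d(\hat\xi'\cdot\nabla'v)\big]-2\nabla v\cdot\nabla\hat\xi_d+O\big(|\nabla v|^2x_d/h^2\big).
\]
The first term integrates to zero. The second integrates to $4A\int v(x',2A)\Delta\varphi\,dx'=O(A^2r^{d-3})$. Since $v$ is harmonic, the third integrates to
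\[
2\int_{\{x_d=2A\}}\hat\xi_d\,\partial_dv=2F_\varphi(w)+O(A^2r^{d-3}).
\]
By \eqref{e.grad} the fourth contributes $O(A^2h^{-2}r^{d-1}\log(h/A))$.

3. (Random part) Along trajectories, $\frac{d}{ds}(D\Psi_s^TD\Psi_s)=D\Psi_s^T(D\xi+D\xi^T)D\Psi_s$. So by \eqref{e.strain}, in $\{|x_d|\leq2A\}$ the matrix $D\Psi_s$ is within $C|s|A/r^2$ of a rotation, and $|D^2\Psi_s|\leq C|s|/r^2$. Thus for $|x_d|<A$ there is a rotation $O$ such that
\[
|O^{-1}(\Psi_sX-\Psi_sx)-(X-x)|\leq\delta\quad\text{for }X\in B_{2\Lambda}(x).
\]
Points outside $B_{2\Lambda}(x)$ are mapped outside $B_\Lambda(\Psi_sx)$. By (Q2),
\[
|f(\Psi_sx,\Psi_s\omega)-f(x,\omega)|\leq\osc_\delta(\omega-x).
\]
Since $\Phi_s=\Psi_s$ preserves volume on $E$, we get $\int_{\Phi_s(E)}f(\cdot,\Psi_s\omega)\leq\int_Ef(\cdot,\omega)+Y_s$. Up to a null set, $\{w_s>0\}$ is the disjoint union of $\Phi_s(E)$ and $\Phi_s(U\cap\{x_d>A\})$. Together with Step 2 this proves \eqref{e.bend}.
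\end{proof}

\section{Linearization of flat minimizers}

\subsection{An approximate Neumann condition}
Fix a smooth radial probability density $\zeta$ supported in the unit ball of $\R^{d-1}$. Let $\zeta_r=r^{1-d}\zeta(\cdot/r)$, and let $*$ denote convolution in $x'$. We often use the following fact. If $v$ is harmonic and $\psi(x')$ is a test function, then
\begin{equation}\label{e.m}
m(t)=\int\psi(x')v(x',t)\,dx'\quad\text{satisfies}\quad m''(t)=-\int\Delta\psi(x')\,v(x',t)\,dx' .
\end{equation}

\begin{proposition}\label{p.neumann}
There is $\eta_0>0$ such that the following holds for $0<\eta\leq\eta_0$ and $C_0\leq A\leq\eta^4r$. With probability at least $1-\exp(\eta^{-3d}-c\eta^6A^3r^{d-3})$, every $A$-flat minimizer $u$ in $B_{3r}$ satisfies
\[
\big|\zeta_r*(\partial_du-1)(y,2A)\big|\leq C\eta\frac Ar\quad\text{for }|y|\leq\eta r .
\]
\end{proposition}

\begin{proof}
Apply \eqref{e.m} on $[2A,2A+r]$ with $v=u-x_d$ and $\psi=\partial_i\zeta_r(y-\cdot)$. Then $|m|\leq CA/r$ and $|m''|\leq CA/r^3$, so $|m'|\leq CA/r^2$. This bounds the $y$-derivative of the quantity in question, and it suffices to treat $y=0$. Use the notation of Section \ref{s.bend} with $h=\eta r$ and $\varphi=\zeta(\cdot/r)$. We first prove that $F_\varphi(u)\geq-C\eta Ar^{d-2}$.

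1. (Finitely many boundary data) Consider the restrictions to $\overline U$ of all $A$-flat minimizers in $B_{3r}$, for all coefficients with values in $[\Lambda^{-1},\Lambda]$. This is a deterministic, uniformly Lipschitz family. On the top face $\{x_d=h\}$ the functions $u-x_d$ are bounded by $A$ and $CA/h$-Lipschitz. Round their values on a grid of spacing $c\eta^3r$. This splits the family into at most $\exp(C\eta^{-3(d-1)}\log\frac1\eta)$ classes, in each of which any two functions differ by at most $\eta^2A$ on the top face.

Fix a class and let $b$ be its pointwise supremum, which is Lipschitz and $A$-flat. Set
\[
S=\{-A<x_d<2A\},\qquad G(\omega)=\min\{J^S(w,U;\omega):w\in b+H^1_0(U)\}.
\]

2. (Comparison) Let $u$ belong to this class and be a minimizer in $B_{3r}$ for the medium $\omega$. We claim that $G(\omega)$ is attained by an $A$-flat function $w\geq u$. Let $w_1$ attain $G(\omega)$. The coefficient of $J^S$ is $1$ outside $S$, so Lemma \ref{l.barrier} gives
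\[
(x_d-2A)_+\leq w_1\leq(x_d+A)_+ .
\]
On functions between these two barriers $J-J^S$ is constant. Since $u\wedge w_1$ has the trace of $u$, it follows that $J^S(u\wedge w_1,U)\geq J^S(u,U)$. By \eqref{e.lattice}, $w=u\vee w_1$ attains $G(\omega)$, and the claim is proved.

3. (Concentration) Apply Lemma \ref{l.bend} to $w$ with $s=\eta^2A$. Because $\varphi\geq0$, we have $\xi_d\geq-CA^2/r^2$ on $\{|x_d|\leq2A\}$, and so $|\Phi_s(E)\setminus S|\leq CsA^2r^{d-3}$. The function $w_s$ is a competitor for $G(\Psi_s\omega)$. Using \eqref{e.means} and $A/h\leq\eta^3$, we obtain
\[
2sF_\varphi(w)\geq-Z-Cs\eta Ar^{d-2},\qquad Z=G(\omega)-G(\Psi_s\omega)+M_s-M_0+Y_s-\E Y_s .
\]
The variable $Z$ does not depend on $u$, and $\E Z=0$. Each of its five random terms is a function of $\omega$ or of $\Psi_s\omega$ to which \eqref{e.mcd} applies with $n\leq CAr^{d-1}$. Hence
\[
\PP(Z>s\eta Ar^{d-2})\leq10\exp(-c\eta^6A^3r^{d-3}).
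\]
Outside this event, $F_\varphi(w)\geq-C\eta Ar^{d-2}$.

4. (Return to $u$) Let $m_u$ and $m_w$ be given by \eqref{e.m} with $\psi=\varphi$ and with $v=u-x_d$ and $v=w-x_d$ respectively. Their derivatives at $2A$ are $F_\varphi(u)$ and $F_\varphi(w)$, and their second derivatives are $O(Ar^{d-3})$. By construction,
\[
m_u(2A)\leq m_w(2A),\qquad m_u(h)\geq m_w(h)-\eta^2Ar^{d-1}.
\]
Taylor's formula gives $(h-2A)(F_\varphi(u)-F_\varphi(w))\geq-C\eta^2Ar^{d-1}$. Thus $F_\varphi(u)\geq-C\eta Ar^{d-2}$.

The opposite bound is proved in the same way, with $b$ the infimum of the class, $S=\{-2A<x_d<A\}$, $w=u\wedge w_1$ and $s=-\eta^2A$. A union bound over the classes finishes the proof.
\end{proof}

\subsection{Summing over scales}
Put $\gamma=1/(12d)$. Let $\rho_0(r)=r^{1/3}$ if $d=2$, and $\rho_0=\rho$ if $d\geq3$. Given $A$, $r$ and a parameter $\ep_1\in(0,1)$, define
\[
\Theta(A,r)=\begin{cases}A^3/r&d=2,\\A^2&d=3,\\A^d&d\geq4,\end{cases}
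\qquad\qquad
\eta_t=\Big(\frac At\Big)^\gamma+\begin{cases}\ep_1(t/r)^\gamma&d=2,\\A^{-1/6}&d=3,\\0&d\geq4.\end{cases}
\]

\begin{lemma}\label{l.normal}
There is $K=K(\ep_1)$ such that, if $K\rho_0(r)\leq A\leq r/K$, then with probability at least $1-e^{-\Theta(A,r)/K}$ every $A$-flat minimizer $u$ in $B_r$ satisfies
\[
|\partial_du(x',t)-1|\leq C\eta_t^{1/3}\frac At+C\frac{At}{r^2}\quad\text{for }|x'|\leq\frac r4,\ \ 2A\leq t\leq\frac r{16}.
\]
The constant $C$ does not depend on $\ep_1$.
\end{lemma}

\begin{proof}
For each dyadic $\ell\leq r/16$ with $\eta_\ell\leq\eta_0$, apply Proposition \ref{p.neumann} at scale $\ell$, with $\eta=\eta_\ell$, at the points of an $\eta_\ell\ell$-net of $\{|x'|\leq r/2\}$. This is allowed since $\eta_\ell\geq(A/\ell)^{1/4}$. For $d=2$, writing $n=r/\ell$, the total probability of failure is at most
\[
\sum_\ell C\ep_1^{-1}n^2\exp\big(\ep_1^{-6}n^{1/4}-c\ep_1^6n^{3/4}A^3/r\big).
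\]
For $d=3$ it is at most $Cr^3\exp(A^{3/2}-cA^2)$. For $d\geq4$ it is at most
\begin{equation}\label{e.fail4}
\sum_\ell Cr^{d-1}\exp\big((\ell/A)^{1/4}-cA^d(\ell/A)^{1/2}\big).
\end{equation}
In each case this is at most $e^{-\Theta/K}$ when $K$ is large.

Suppose there is no failure. Let $V=\partial_du-1$ and $V_\ell=\zeta_\ell*V$. The function $V_\ell$ is harmonic in the upper half ball of radius $r/4$ centered at $z=(x',2A)$. It is bounded by $C\eta_\ell A/\ell$ on the flat part of the boundary, and by $CA/y_d$ at points $y$ of the spherical part. By odd reflection, the Poisson kernel of the half ball from $(x',t)$ to such a point is at most $Cty_d/r^{d+1}$. Also $|V-V_\ell|\leq C\ell A/t^2$ at $(x',t)$, by interior estimates. Therefore
\[
|V(x',t)|\leq C\Big(\eta_\ell\frac t\ell+\frac\ell t\Big)\frac At+C\frac{At}{r^2}.
\]
If $\eta_t$ is small, choose a dyadic $\ell\in(\frac12t\eta_t^{1/2},t\eta_t^{1/2}]$. Then $\eta_\ell\leq(t/\ell)^\gamma\eta_t\leq\eta_0$, and the expression in parentheses is at most $C\eta_t^{1/3}$. If $\eta_t$ is not small, the claim follows from \eqref{e.grad}.
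\end{proof}

\begin{proposition}[Harmonic approximation]\label{p.harm}
For each $\ep>0$ there is $K$ such that, if $K\rho_0(r)\leq A\leq r/K$, then the following holds with probability at least $1-e^{-\Theta(A,r)/K}$. For every $A$-flat minimizer $u$ in $B_r$ there is a harmonic function $p$ in $B_{r/20}$, even in $x_d$, with $|p|\leq A$ and
\begin{equation}\label{e.harm}
(x_d+p-\ep A)_+\leq u\leq(x_d+p+\ep A)_+\quad\text{in }B_{r/20}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau\in(0,1)$. Choose $\ep_1$ small and $K_1$ large so that, for all large $K$,
\[
\int_{K_1A}^r\eta_t^{1/3}\,\frac{dt}t\leq\tau .
\]
For $d=3$ this uses $A^{-1/18}\log r\leq K^{-1/18}$. Take $K_2$ from Lemma \ref{l.small}. Intersect the event of Lemma \ref{l.normal} with the event that the medium is $K_2$-uniform at $(y,A)$ for all $y\in B_r$. By \eqref{e.uniform} the intersection has the required probability if $K$ is large.

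On this event, use Lemma \ref{l.small} for $|t|\leq K_1A$, and integrate Lemma \ref{l.normal} for larger $t$. We obtain numbers $|a(x')|\leq A$ such that
\begin{equation}\label{e.line}
\Big(t+a(x')-CA\big(\tau+\tfrac{t^2}{r^2}\big)\Big)_+\leq u(x',t)\leq\Big(t+a(x')+CA\big(\tau+\tfrac{t^2}{r^2}\big)\Big)_+
\end{equation}
for $|x'|\leq r/4$ and $|t|\leq r/16$.

It remains to show that \eqref{e.line} implies \eqref{e.harm} when $\tau$ and $A/r$ are small in terms of $\ep$. Take a sequence along which both tend to zero. Along a subsequence, $(u(rx)-rx_d)/A$ converges locally uniformly in the open upper half of $B_1$ to a harmonic function $\bar p$ with $|\bar p|\leq1$. By \eqref{e.line} the functions $a(r\,\cdot)/A$ converge uniformly to a continuous $\bar a$, and $|\bar p(x',t)-\bar a(x')|\leq Ct^2$. So in \eqref{e.m}, with $v=\bar p$, we have $m'(0+)=0$ for every test function. Hence the even extension of $\bar p$ is harmonic in $B_{1/16}$. Now \eqref{e.harm} eventually holds with $p=A\bar p(\cdot/r)$: it follows from \eqref{e.line} where $|x_d|/r$ is small, and from the convergence and $A$-flatness elsewhere.
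\end{proof}

\section{Flat free boundaries are (large scale) $C^{1,\alpha}$}

We use below that $\rho$ is increasing, and that $\rho(r)/\sqrt r$ is decreasing up to a constant factor.

\begin{proof}[Proof of Theorem \ref{t.reg}]
The parameters $\mu$, $\ep$, $\delta_0$ and $t_0$ are chosen in this order. Let $K=K(\ep)$ be as in Proposition \ref{p.harm}.

1. (Good events) For $z\in\Z^d$ and $t\geq t_0$, let $\Omega_t(z)$ be the event that the conclusion of that proposition holds about $(z,\nu')$ for all dyadic $r'\geq1$, all dyadic $A'\in[t\rho(r'),r'/K]$, and all $\nu'$ in a fixed $1/r'$-net of the sphere. We take these events to be translates of $\Omega_t(0)$. Since $\Theta(A',r')\geq t\log(2+r')$,
\[
\PP(\Omega_t(z)^c)\leq\sum_{r'}C(r')^d(2+r')^{-t/K}\leq Ce^{-t/C}.
\]
For $y\in z+[0,1)^d$ let $t$ be the least integer $t\geq t_0$ for which $\Omega_t(z)$ holds. We will set $\cX(y)=Ct$.

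2. (One step) Suppose $u$ is $A$-flat in $B_r(y)$ about $(y,\nu)$, with $t\rho(r)\leq A\leq\delta_0r$. If $t_0$ is large, then $A\geq\sqrt d+1$ and $\mu r\geq\sqrt d$. Take dyadic $r'\in(r/4,r/2]$ and $A'\in[2A,4A)$, and a net point $\nu'$ nearest to $\nu$. Then $u$ is $A'$-flat in $B_{r'}(z)$ about $(z,\nu')$. If $\delta_0\leq1/(16K)$ we obtain a function $p$ as in \eqref{e.harm}.

The vector $e=\nabla p(z)$ is orthogonal to $\nu'$, and $|e|\leq CA/r$. In $B_{\mu r}(y)$,
\[
|p(x)-p(y)-e\cdot(x-y)|\leq C\mu^2A.
\]
Since $y$ is a free boundary point, $|(y-z)\cdot\nu'+p(y)|\leq\ep A'$. The unit vector $\nu''=(\nu'+e)/|\nu'+e|$ is within $|e|^2$ of $\nu'+e$. Thus $u$ is $C(\mu^2+\ep+\delta_0)A$-flat in $B_{\mu r}(y)$ about $(y,\nu'')$, and $|\nu''-\nu|\leq CA/r$. Fix the parameters so that $C(\mu^2+\ep+\delta_0)\leq\mu^{1+\alpha}$.

3. (Iteration) Let $r_j=\mu^jR$, $a_0=\max\{\delta R,t\rho(R)\}$ and $a_{j+1}=\max\{\mu^{1+\alpha}a_j,t\rho(r_{j+1})\}$. Step 2 can be repeated until the first index $j_*$ with $t\rho(r_{j_*})>\delta_0r_{j_*}$. For $j\leq j_*$ it gives $a_j$-flatness in $B_{r_j}(y)$ about some $(y,\nu_j)$, where
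\[
a_j\leq\mu^{j(1+\alpha)}\delta R+Ct\rho(r_j),\qquad|\nu_j-\nu|\leq C\sum_{i<j}\frac{a_i}{r_i}\leq C\delta+Ct\frac{\rho(r_j)}{r_j}.
\]
This proves the theorem for $r\geq r_{j_*}$. For smaller $r$ we have $r\leq Ct\rho(r)$. Then $\nu_r=\nu$ works, since $u$ is $Cr$-flat in $B_r(y)$ by \eqref{e.AC} or by hypothesis.
\end{proof}

From now on $\alpha=1/2$. Under the hypotheses of Theorem \ref{t.reg}, its two estimates combine to give:
\begin{equation}\label{e.fixeddir}
u\text{ is }C\big(\delta r+\cX(y)\rho(r)\big)\text{-flat in $B_r(y)$ about $(y,\nu)$, for }1\leq r\leq R .
\end{equation}

\begin{corollary}\label{c.liouville}
Almost surely, for each entire minimizer $u$ which is flat at infinity there is $\nu$ such that $u$ is $C\cX(y)\rho(r)$-flat in $B_r(y)$ about $(y,\nu)$, for all $y\in\partial\{u>0\}$ and $r\geq1$.
\end{corollary}

\begin{proof}
First let $y$ be the point in the definition. For each $R\geq1$, Theorem \ref{t.reg} applied in a much larger ball shows that $u$ is $2\cX(y)\rho(R)$-flat in $B_R(y)$ about some $(y,\nu_R)$. Apply \eqref{e.fixeddir}, and let $R\to\infty$ along a sequence with $\nu_R\to\nu$. This proves the claim at $y$. At any other free boundary point $y'$, it follows that $u$ is $o(R)$-flat in $B_R(y')$ about $(y',\nu)$. Apply \eqref{e.fixeddir} again and let $R\to\infty$.
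\end{proof}

\section{Rate of homogenization in the maximum norm}

The upper bounds for $\Wm$ in Theorem \ref{t.rate} follow by integrating the next estimate.

\begin{proposition}\label{p.max}
Let $R\geq1$ and $A\geq C\rho_0(R)$. With probability at least $1-Ce^{-c\Theta(A,R)}$, every minimizer in $B_R$ with boundary values $(x_d)_+$ is $A$-flat.
\end{proposition}

We compare with solutions in the half space $\Pi=\{x_d<2R\}$, whose free boundaries do not meet the fixed boundary. A \emph{reference solution} is a minimizer $w$ in $\Pi$ with
\[
\pi_-\leq w\leq\pi_+,\qquad\pi_\pm=\big(2R-\Lambda^{\mp1}(2R-x_d)\big)_+ .
\]
To construct one, minimize in $\Pi\cap B_n$ with data $(x_d)_+$ and use Lemmas \ref{l.barrier} and \ref{l.compact}. For $y\in\R^{d-1}$ write $Z_t(y)=\Pi\cap\{|x'-y|<t\}$. The following deterministic lemma is proved in the Appendix.

\begin{lemma}\label{l.slab}
(a) For each $\delta>0$ there is $K_3$ such that, if the medium is $K_3$-uniform at $(y,R)$, then every reference solution is $\delta R$-flat in $Z_R(y)$.

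(b) There is $\ep>0$ with the following property. Let $A\leq\ep R$, and let a reference solution $w$ be $A$-flat in $Z_{R/\ep}(y)$. Suppose $w$ has an approximation as in Proposition \ref{p.harm} for each ball $B_R(z)\subset Z_{R/\ep}(y)$ with $z\in\frac R{100d}\Z^{d-1}$. Then $w$ is $A/2$-flat in $Z_R(y)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p.max}]
Take $\ep$ from (b), take $K=K(\ep)$ from Proposition \ref{p.harm}, and put $\delta=\frac14\min\{\ep,1/K\}$. Since $0\leq u\leq R$, each minimizer $u$ is $2R$-flat. After adjusting constants, it suffices to prove $2A$-flatness for $A\leq\delta R$.

Choose $n$ with $\delta R\leq2^nA<2\delta R$, and let $Z^j=Z_{(2+j/\ep)R}(0)$. Require $K_3$-uniformity at $(y,R)$ for all $y\in Z^n\cap\R^{d-1}$. For $1\leq j\leq n$, require the conclusion of Proposition \ref{p.harm}, with width $2^jA$, in those balls of (b) which lie in $Z^j$. The probability of failure is at most
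\[
C(1+n)^de^{-cR^d}+\sum_{j=1}^nC(1+j)^{d-1}e^{-\Theta(2^jA,R)/K}\leq Ce^{-c\Theta(A,R)}.
\]
Otherwise, Lemma \ref{l.slab} and downward induction show that every reference solution is $2^jA$-flat in $Z^j$. In particular it is $A$-flat in $Z_{2R}(0)$.

Apply this with the origin moved to $-Ae_d$. All the corresponding reference solutions $w$ satisfy $(x_d)_+\leq w\leq(x_d+2A)_+$ on $\overline{B_R}$. Fix one of them. Then $u\wedge w$ has the trace of $u$, so \eqref{e.lattice} gives $J(u\vee w,B_R)\leq J(w,B_R)$. By Lemma \ref{l.barrier}, $u$ lies below the translated barrier $\pi_+$. Hence $u\vee w$, extended by $w$, is another reference solution, and $u\leq(x_d+2A)_+$. The lower bound follows in the same way, using the origin $Ae_d$ and $u\wedge w$.
\end{proof}

\section{Plane-like minimizers in dimensions $d\geq4$}

Throughout this section $d\geq4$ and $\sigma=\gamma/10$. In these dimensions $\eta_t$ decays like a power of $t$, which outweighs the growth of $\rho$.

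\begin{lemma}\label{l.ray}
Given $C_1$, there is a $\Z^d$-stationary field $\cR\geq1$, constant on unit cubes and with all moments finite, such that almost surely the following holds. Let $R\geq C$, and let $u$ be a minimizer in $B_R(x)$ with $x\in\partial\{u>0\}$. Suppose $u$ is $C_1\cX(x)\rho(r)$-flat in $B_r(x)$ about $(x,\nu)$ for all $1\leq r\leq R$. Then
\begin{align}
|\partial_\nu u(x+t\nu)-1|&\leq Ct^{-1-\sigma}&&\text{for }\cR(x)\leq t\leq R^{1-\sigma},\label{e.ray1}\\
|u(x+t\nu)-t|&\leq C\cR(x)&&\text{for }0\leq t\leq R^{1-\sigma}.\label{e.ray2}
\end{align}
\end{lemma}

\begin{proof}
Let $x\in z+[0,1)^d$ with $z\in\Z^d$. For large dyadic $r'$, consider the events of Lemma \ref{l.normal} with radius $r'$ and $A=2(r')^\sigma$, about $(z,\nu')$ for $\nu'$ in a $1/r'$-net. One of them fails with probability at most $C\exp(-c(r')^{\sigma d})$. Choose $\cR(x)$ to be the least integer, above a large constant, such that none fails for $r'\geq\cR(x)/4$ and $C_1\cX(x)\rho(r)\leq r^\sigma$ for $r\geq\cR(x)$. All its moments are finite.

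Given $t$ as in \eqref{e.ray1}, define $r$ by $t=r^{1-\sigma}$. Take a dyadic $r'\in(r/4,r/2]$ and a net point $\nu'$ nearest to $\nu$. Then $u$ is $A$-flat in $B_{r'}(z)$ about $(z,\nu')$, and $x+t\nu$ is within distance $C$ of $z+t\nu'$. By Lemma \ref{l.normal},
\[
t\,|\partial_\nu u(x+t\nu)-1|\leq CA\Big(\frac At\Big)^{\gamma/3}+C\frac{At^2}{r^2}+C\frac tr\leq Cr^{-\sigma}.
\]
The term $Ct/r$ accounts for the change from $\nu'$ to $\nu$. This proves \eqref{e.ray1}. Integrating it, and using \eqref{e.AC} for $t\leq\cR(x)$, gives \eqref{e.ray2}.
\end{proof}

Fix $C_1$ large enough for the two applications below, and then a large constant $C_2$. Define
\[
\cY_0(y)=\sup\{C_2\cR(x):|x-y|\leq C_2\cR(x)\},\qquad\cY(y)=\sup_{B_1(y)}\cY_0 .
\]
A union bound over unit cubes shows that $\sup_{B_1}\cY$ has all moments finite.

\subsection{The Liouville property}

\begin{proof}[Proof of Theorem \ref{t.plane}(ii)]
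Take $\nu$ from Corollary \ref{c.liouville}, and let $v(x)=u(x)-x\cdot\nu$. Lemma \ref{l.ray} applies at each free boundary point $x$, with $R$ arbitrarily large. By \eqref{e.ray1}, $v(x+t\nu)$ has a limit $-c$ as $t\to\infty$. The limit does not depend on $x$, since \eqref{e.grad} gives $\nabla v(\cdot+t\nu)\to0$ locally uniformly. By \eqref{e.ray2}, $|x\cdot\nu-c|\leq C\cR(x)$.

Now let $y\cdot\nu=c$. Put $t_*=\inf\{t:u(y+t\nu)>0\}$, which is finite by flatness. Then $x=y+t_*\nu$ is a free boundary point, and $|x-y|\leq C\cR(x)$. On the line $y+\R\nu$, the function $u$ vanishes below $x$ and satisfies \eqref{e.ray2} above $x$. Hence $W(u;y,\nu)\leq C_2\cR(x)\leq\cY_0(y)$.
\end{proof}

\subsection{Bounded fluctuations and existence}

\begin{proposition}\label{p.local}
For large $R$, with probability at least $1-R^{-10}$, we have $W(u_R;y,e_d)\leq\cY_0(y)$ for all $y\in\R^{d-1}$ with $|y|\leq R/2$.
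\end{proposition}

\begin{proof}
Write $u=u_R$ and $v=u-x_d$. Set
\[
A=C\rho(R),\qquad\ell=R^{1-2\sigma},\qquad T=(R/4)^{1-\sigma},\qquad\eta=(A/\ell)^\gamma\leq R^{-5\sigma},
\]
and $v_\ell=\zeta_\ell*v$. Apply Proposition \ref{p.max}, and apply Proposition \ref{p.neumann} at scale $\ell$ on an $\eta\ell$-net, estimating the failure probability as in \eqref{e.fail4}. With the stated probability, $u$ is $A$-flat and
\[
|\partial_dv_\ell(x',2A)|\leq\lambda:=C\eta A/\ell\quad\text{for }|x'|\leq R-5\ell .
\]

1. (Large heights) We claim that $|v|\leq1$ on $\{|x'|\leq R/2,\ x_d\geq T/2\}$. Since $v$ vanishes on the upper half of $\partial B_R$, the bound $|\nabla v|\leq CA/x_d$ holds up to that boundary for $x_d\geq2A$. Let $D$ be the upper half of $B_{R-6\ell}(2Ae_d)$. On its spherical boundary, $|v_\ell|\leq CA\min\{1,\ell/x_d\}$.

Let $p$ be harmonic in the full ball, with boundary values $CA\min\{1,\ell/|x_d-2A|\}$. The harmonic functions $p+\lambda(R-x_d)\pm v_\ell$ are nonnegative on the spherical part of $\partial D$. They have nonnegative outer normal derivative on the flat part. By the maximum principle and Hopf's lemma,
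\[
|v_\ell|\leq p+\lambda R\quad\text{in }D .
\]
For $|x'|\leq R/2$ the Poisson formula gives $p\leq CA(\ell/R)\log R$. Also $\lambda R\leq CAR^{-3\sigma}$. At heights $x_d\geq T/2$ we have $|v-v_\ell|\leq CA\ell/T$ in $D$, and $|v|\leq CA\ell/T$ outside $D$. All these bounds are $O(AR^{-\sigma})$, which proves the claim.

2. (Down to the free boundary) Let $|y|\leq R/2$, and let $x=y+t_*e_d$ with $t_*$ as in the preceding proof. Then $u$ is $2A$-flat in $B_{R/4}(x)$ about $(x,e_d)$. By \eqref{e.fixeddir}, Lemma \ref{l.ray} applies in this ball, and so
\[
|u(x+te_d)-t|\leq C\cR(x)\quad\text{for }0\leq t\leq T.
\]
Comparing with Step 1 at $t=T$ gives $|x-y|=|x_d|\leq C\cR(x)$. The two estimates together cover the part of the line above $x$, and $u=0$ below $x$. Hence $W(u;y,e_d)\leq C_2\cR(x)\leq\cY_0(y)$.
\end{proof}

Since $W\leq2R$ always, Proposition \ref{p.local} gives $\Wt(R)\leq C$.

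\begin{proof}[Proof of Theorem \ref{t.plane}(i)]
Let $R\to\infty$ through the integers. By Proposition \ref{p.local}, the Borel--Cantelli lemma and Lemma \ref{l.compact}, almost surely a subsequence of $u_R$ converges to an entire minimizer with $W\leq\cY_0$ on $\{x_d=0\}$. Lemma \ref{l.ray} holds for all directions at once. So the same argument, with the same field $\cY_0$, works for any given $(\nu,c)$, and hence almost surely for a countable dense set of pairs. For a general pair, approximate it from this set and use Lemma \ref{l.compact} once more. The limit satisfies \eqref{e.planelike}.
\end{proof}

\section{Lower bounds}

We now assume (Q4) and finish the proof of Theorem \ref{t.rate}.

\subsection{Dimensions $d\geq4$}
By (Q4) there is an intensity $\lambda>0$ for which the mean $\bar q$ of $q^2$ differs from $1$. For $y\in\R^{d-1}$, consider the event that the average of $Q^2$ is within $1/K$ of $\bar q$ on every cube of the grid $(\ell/K)\Z^d$ meeting $B_\ell(y)$. If $K$ is large and $B_\ell(y)\subset B_R$, then on this event
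\[
\fint_{\{|x'-y|<\ell\}}W(x')\,dx'\geq\ell/K .
\]
Otherwise there would be rescaled minimizers converging in $L^1(B_1)$ to $(x_d)_+$, with coefficients converging weakly-$*$ to $\bar q$. They are subharmonic, hence locally bounded. By Lemma \ref{l.compact}, $(x_d)_+$ would be a minimizer for $Q^2\equiv\bar q$, contradicting the free boundary condition.

At intensity $\lambda$ this event has probability at least $1/2$ for $\ell\geq\ell_0$. It depends only on $\omega\cap B_{C\ell}(y)$, and on this ball the two Poisson laws have relative entropy $O(\ell^d)$. So at unit intensity its probability is at least $e^{-C\ell^d}$. Taking $\ell=\ell_0$ and $y=0$ gives $\Wt\geq c$. Now take $\ell=c(\log R)^{1/d}$, so that the probability is at least $R^{-1/2}$. There are $cR/\ell$ centers for which the events are independent. One of them occurs with probability tending to $1$, and thus $\Wm\geq c(\log R)^{1/d}$.

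\subsection{Dimensions two and three}
Let $L=R$ if $d=2$ and $L=\log R$ if $d=3$. We prove that $\Wt\geq cL^{1/3}$. By Proposition \ref{p.max} we can take $A=C\rho(R)$ so that $u=u_R$ is $A$-flat with probability at least $1-R^{-100}$. Put
\[
H=K(1+\Wt),
\]
with $K$ a large constant fixed in Step 4. We may assume $H\leq A/4$, since otherwise the bound already holds for large $R$.

1. (A test function) Let $\theta\in C_c^\infty(B_1)$ be radial and equal to $1$ on $B_{1/2}$, and let $r_1=R/4$. For $d=2$ put $r_0=r_1$ and $\bar\varphi(x)=\theta(x/r_1)$. For $d=3$ take $r_0=2^{-n}r_1$ comparable to $R^{1/2}$, and put
\[
\bar\varphi(x)=|x|^{-1}\big(\theta(x/r_1)-\theta(x/r_0)\big).
\]
Let $\varphi=\bar\varphi(\cdot,0)$. In both cases
\[
\int_{\R^d}|\Delta\bar\varphi|\leq C,\qquad cL\leq\int_{\R^{d-1}}\varphi^2\leq CL,\qquad\int_{\R^{d-1}}|\nabla\varphi|^2+|\varphi\Delta\varphi|\leq\frac CR .
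\]
Moreover $\varphi=\sum_rr^{2-d}\varphi_r$, where $r=2^{-j}r_1$ runs through scales in $[r_0,r_1]$ and $\varphi_r$ is as in Section \ref{s.bend}. When $u$ is $A$-flat, Green's formula gives
\[
F_\varphi(u)=\int_{\{x_d>2A\}}(u-x_d)\,\Delta\bar\varphi(x-2Ae_d)\,dx .
\]
Since $|u-x_d|\leq W(x')$ for $x_d>0$, Minkowski's inequality yields
\begin{equation}\label{e.Fbound}
\E\big[F_\varphi(u)^2\one_{\{u\text{ is $A$-flat}\}}\big]\leq C\Wt^2 .
\end{equation}

Let $\beta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Define
\[
\psi(x)=\varphi(x')\beta(x_d/H),\qquad N=\sum_{X\in\omega}\psi(X)-\int\psi .
\]
Then $\E N=0$ and $\E N^2=\int\psi^2\leq CHL$. Let $N_*=R^{1/100}(AL)^{1/2}$, and let $\mathcal G$ be the event that $u$ is $A$-flat and $|N|\leq N_*$. By Bernstein's inequality, $\PP(\mathcal G^c)\leq2R^{-100}$.

2. (Integration by parts) Let $G(\omega)=J(u,B_R)$ be the minimal energy, and let
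\[
k(x)=\E[G(\omega\cup\{x\})-G(\omega)],\qquad\text{so that }|k|\leq C.
\]
Fix one of the scales $r$. Apply Lemma \ref{l.bend} with $\varphi_r$, $h=r$ and $S=\R^d$, at the times $\pm s$, where $s=R^{-20}$. On $\mathcal G$,
\[
G(\Psi_{\pm s}\omega)-G(\omega)-M_{\pm s}+M_0\leq\pm2sF_{\varphi_r}(u)+Y_{\pm s}+CsA^2r^{d-3}\log R .
\]
Multiply these two inequalities by $N_*\pm N\geq0$, add them, and integrate over $\mathcal G$. The left sides displayed above are always $O(R^d)$, so we may extend their integrals to the whole space at a cost $O(R^{-45})$. They have mean zero. Furthermore $N$ depends only on points with $|x_d|\leq A/2$, while $M_{\pm s}$ and $M_0$ depend only on points with $x_d>A/2$. So these variables are uncorrelated with $N$. Using \eqref{e.means}, we find
\[
\E\big[N\,(G(\Psi_s\omega)-G(\Psi_{-s}\omega))\big]\leq4s\,\E[NF_{\varphi_r}(u)\one_{\mathcal G}]+CsN_*A^2r^{d-3}\log R .
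\]
Let $\xi_r$ be the field \eqref{e.xi} for $\varphi_r$. By invariance of the law and the Mecke formula, the left side equals
\[
\int k(x)\big(\psi(\Psi_{-s}x)-\psi(\Psi_sx)\big)\,dx=-2s\int k\,\xi_r\cdot\nabla\psi\,dx+O(s^2R^d).
\]
The same argument applies to $-\psi$. Divide by $2s$ and sum over $r$ with the weights $r^{2-d}$. With $\xi=(-x_d\nabla\varphi,\varphi+\frac12x_d^2\Delta\varphi)$, the Cauchy--Schwarz inequality and \eqref{e.Fbound} give
\begin{equation}\label{e.cov}
\Big|\int k\,\xi\cdot\nabla\psi\Big|\leq2\big|\E[NF_\varphi(u)\one_{\mathcal G}]\big|+C\frac{N_*A^2\log R}{r_0}\leq C(HL)^{1/2}\Wt+o(L).
\end{equation}

3. (The effect of one point) The function $D_x=f(\cdot,\omega\cup\{x\})-f(\cdot,\omega)$ is bounded and supported in $B_\Lambda(x)$, and $\E\int D_x=\kappa$. Using each minimizer as a competitor for the other, for $x\in B_{R/2}$,
\[
\int D_x\one_{\{u(\omega\cup\{x\})>0\}}\leq G(\omega\cup\{x\})-G(\omega)\leq\int D_x\one_{\{u(\omega)>0\}} .
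\]
Let $\square$ be a unit cube which meets $\{|x'|\leq R/4,\ H\leq|x_d|\leq2H\}$. Let $e(\omega)$ be the measure of the set of points $y$ within distance $\Lambda$ of $\square$ at which $\one_{\{u>0\}}(y)\neq\one_{\{y_d>0\}}$. At such a point $W(y')\geq|y_d|\geq H/2$. Thus $e\leq C$, and $\E e\leq CK^{-2}$ by Chebyshev's inequality. By the Mecke formula and Cauchy--Schwarz,
\begin{equation}\label{e.k}
\int_\square|k-\kappa\one_{\{x_d>0\}}|\,dx\leq C\,\E\big[(1+\#(\omega\cap\square))\,e\big]\leq\frac CK .
\end{equation}

4. (Conclusion) We have $\xi\cdot\nabla\psi=\varphi^2H^{-1}\beta'(x_d/H)$ up to an error whose $L^1$ norm is at most $CA^2/R=o(L)$. Since $\int_0^\infty\beta'=-1$, summing \eqref{e.k} over cubes gives
\[
\Big|\int k\,\xi\cdot\nabla\psi\Big|\geq|\kappa|\int\varphi^2-\frac{CL}K-o(L).
\]
Fix $K$ so that the right side is at least $cL$ for large $R$. Then \eqref{e.cov} yields $(1+\Wt)\Wt^2\geq cL$, and so $\Wt\geq cL^{1/3}$. This completes the proof of Theorem \ref{t.rate}.\qed

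\appendix
\section{Proofs of technical results}

\subsection{Proof of Lemma \ref{l.barrier}}
Let $g\geq0$ and $g-\pi\in H^1_0(U)$. Since $\int_U\partial_d(g-\pi)=0$,
\[
\int_U|\nabla g|^2+\lambda^2\one_{\{g>0\}}-\int_U|\nabla\pi|^2+\lambda^2\one_{\{\pi>0\}}=\int_{U\cap\{g>0\}}|\nabla g-\lambda e_d|^2 .
\]
If the right side vanishes, then $\partial_1(g-\pi)=0$, and so $g=\pi$. Take $g=u\vee\pi$ in the first case and $g=u\wedge\pi$ in the second. By the hypothesis on $Q$, the difference $J(g,U)-J(\pi,U)$ is at least the displayed quantity. By \eqref{e.lattice} and the minimality of $u$, it is nonpositive. Hence $g=\pi$.\qed

\subsection{Proof of Lemma \ref{l.compact}}
By \eqref{e.AC} a subsequence converges locally uniformly to a locally Lipschitz function $u$, harmonic in $\{u>0\}$. The identity $\int\chi|\nabla u|^2=\frac12\int u^2\Delta\chi$, for test functions $\chi$, holds for $u$ and for each $u_n$. So the convergence is strong in $H^1_{loc}$. Let $V\Subset U$ be open, and let $J_n$ be the functional with coefficient $Q_n$. Since $\one_{\{u_n>0\}}\one_{\{u>0\}}\to\one_{\{u>0\}}$ in $L^1(V)$, we have $J(u,V)\leq\liminf J_n(u_n,V)$.

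Let $g\geq0$ agree with $u$ outside a compact set $V'\subset V$. Take $\chi\in C_c^\infty(V;[0,1])$ equal to $1$ on $V'$. Comparing $u_n$ with $\chi g+(1-\chi)u_n$ gives
\[
J(u,V)\leq J(g,V)+\Lambda^2|V\setminus V'|.
\]
Letting $V'$ increase to $V$ shows that $u$ is a minimizer. The other assertions follow from uniform convergence and the non-degeneracy in \eqref{e.AC}.\qed

\subsection{Proof of Lemma \ref{l.slab}}
(a) Argue by contradiction and rescale by $2R$. The barriers $\pi_\pm$ give control near the top of $\Pi$ and far below. By Lemma \ref{l.compact} it therefore suffices to show that a reference solution $w$ of $J_0$ in $\{x_d<1\}$ equals $(x_d)_+$.

Let $b=\inf\{x_d:w(x)>0\}$. The maximum principle in the slab $\{b<x_d<1\}$ gives $w\leq(x_d-b)_+/(1-b)$. A limit of horizontal translates of $w$ obeys the same bound and has a free boundary point on $\{x_d=b\}$. The viscosity condition gives $1/(1-b)\geq1$. So $b\geq0$ and $w\leq(x_d)_+$. Next let $b'=\sup\{x_d:w(x)=0\}$. Then $w\geq(x_d-b')_+/(1-b')$, and the same argument gives $b'\leq0$ and $w\geq(x_d)_+$.

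(b) Take counterexamples with $\ep\to0$, translated so that $y=0$. Along a subsequence, $(w(Rx)-Rx_d)/A$ converges locally uniformly in $\{0<x_d\leq2\}$ to a bounded harmonic function $v$ which vanishes on $\{x_d=2\}$. The rescaled approximations $p(R\,\cdot)/A$ converge locally uniformly to even harmonic extensions of $v$. Their domains are balls of radius $1/20$, and the concentric balls of half that radius cover a strip around $\{x_d=0\}$. So $v$ extends to a bounded harmonic function in $\{|x_d|<2\}$ with zero boundary values, and $v=0$. Using \eqref{e.harm} in the strip and the convergence above it, we find that $w$ is $o(A)$-flat in $Z_R(0)$. This is a contradiction.\qed

\end{document}
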